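\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,booktabs,enumitem,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\B}{\{0,1\}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\key}{key}

\begin{document}

\title{Nearly optimal Merkle puzzles against quantum eavesdroppers\\ in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a two-message key agreement protocol in the random oracle model in which two classical parties run in expected \emph{time} $n$, while a quantum eavesdropper making $n^2/\polylog n$ queries has negligible advantage. This is optimal for classical parties up to logarithmic factors, even against classical eavesdroppers. To our knowledge, the best previous bounds for time-efficient parties were $n^{7/6}$ for classical parties and $n^{7/4}$ for quantum parties, due to Brassard et al.\ (CRYPTO 2011, J.\ Cryptology 2019) and Belovs et al.\ (TQC 2017). Larger gaps were known when only the oracle queries of the parties are counted.

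The main ingredient is a puzzle that takes polylogarithmic time to generate and nearly linear time to solve, and that admits no more than a polylogarithmic quantum speedup. As in Kothari's separations for subcube partition complexity, we build it in stages, alternating composition with a step that removes ambiguity from certificates. The protocol is obtained by composing this puzzle with itself.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\paragraph{Key agreement from a random oracle.}
Alice and Bob share no secret, talk over a public authenticated channel, and have access to a random function. They wish to agree on a key that is hidden from an eavesdropper, Eve, who sees their messages and can query the same function. Her \emph{advantage} is the difference between her acceptance probabilities when she is given Bob's key and when she is given a uniformly random string.

Merkle \cite{Mer78} gave a protocol in which the parties work for time about $n$ and a classical Eve needs about $n^2$ queries. Improving on Impagliazzo and Rudich \cite{IR89}, Barak and Mahmoody \cite{BM09} showed that this cannot be beaten: if classical parties make at most $n$ queries and agree with probability $\rho$, then for every $\gamma>0$ a classical Eve finds Bob's key with probability at least $\rho-\gamma$ using $O(n^2/\gamma^2)$ queries. By truncation, the $O(n^2)$ attack also applies to protocols of expected cost $n$.

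\paragraph{Quantum eavesdroppers.}
If Eve can query the oracle in superposition, Grover's algorithm breaks Merkle's protocol with $O(n)$ queries. Brassard and Salvail \cite{BS08} asked whether the quadratic gap can be restored, and whether classical parties can have any security at all. Brassard, H{\o}yer, Kalach, Kaplan, Laplante, and Salvail \cite{BHK+19} gave protocols with security $n^{3/2-\eps}$ for classical parties and $n^{2-\eps}$ for quantum parties, and Belovs et al.\ \cite{BBH+17} proved these bounds on average, as cryptography requires. Very recently, Bouaziz--Ermann \cite{Bou26} obtained a near-quadratic query gap for classical parties.

In these results $n$ counts oracle queries. The protocols of \cite{BHK+19} make Alice solve a $k$-sum instance, where $k$ grows as $\eps$ shrinks, and the known algorithms for this take time $n^{\Omega(k)}$. For small $\eps$, Alice therefore works for much longer than the number of queries that Eve is proved to need. Both \cite{BHK+19} and \cite{BBH+17} point out this limitation. When the running time of the parties is counted, their guarantees drop to $n^{7/6}$ for classical parties and $n^{7/4}$ for quantum parties, and it was left open whether higher security is compatible with time efficiency. We show that classical parties can have essentially the full quadratic gap in running time.

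\begin{restatable}{theorem}{main}
\label{thm:main}
There is a two-message key agreement protocol in the random oracle model in which Alice and Bob are classical, run in expected time at most $n$, and agree except with probability $n^{-\Omega(\log\log n)}$. Every quantum eavesdropper that makes at most $n^2/\log^{C}n$ queries has advantage $n^{-\Omega(\log\log n)}$, where $C$ is an absolute constant.
\end{restatable}

Eve's computation between queries is unrestricted. Table~\ref{tab:known} lists the known bounds. The near-quadratic gap in queries is due to \cite{Bou26}; we know that work only as a statement about queries and have not compared its protocol with ours. The contribution of Theorem~\ref{thm:main} is the gap in time, with only a polylogarithmic loss. We have not optimized $C$.

\begin{table}[t]
\centering
\begin{tabular}{llll}\toprule
Honest parties & Cost $n$ measures & Security against quantum Eve & Reference\\ \midrule
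classical & queries & $n^{3/2-\eps}$ & \cite{BHK+19,BBH+17}\\
quantum & queries & $n^{2-\eps}$ & \cite{BHK+19,BBH+17}\\
classical & queries & near-quadratic & \cite{Bou26}\\ \midrule
classical & time & $n^{7/6}$ & \cite{BHK+19,BBH+17}\\
quantum & time & $n^{7/4}$ & \cite{BHK+19,BBH+17}\\
classical & time & $n^2/\polylog n$ & Theorem~\ref{thm:main}\\ \midrule
\multicolumn{4}{c}{Every protocol with classical parties is broken with $O(n^2)$ queries \cite{BM09}}\\ \bottomrule
\end{tabular}
\caption{Known gaps between the cost of the honest parties and that of a quantum eavesdropper.}
\label{tab:known}
\end{table}

\paragraph{Puzzles without a quantum speedup.}
A puzzle is made by choosing a random secret and publishing a hint that depends on the secret and on the oracle. In Merkle's puzzle the hint is the hash of the secret, and Grover's algorithm gives a quadratic speedup. A planted $k$-sum has almost no quantum speedup in queries when $k$ is large, but no fast algorithm for it is known. We construct a puzzle that has the good properties of both.

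\begin{restatable}{theorem}{puzzle}
\label{thm:puzzle}
For every sufficiently large power of two $N$, there is a puzzle whose hint can be computed in time $\polylog N$, and whose secret is found by a classical algorithm in expected time $N\polylog N$, except with probability $N^{-\Omega(\log\log N)}$. Every quantum algorithm that makes at most $N/\log^3N$ queries finds the secret with probability $N^{-\Omega(\log\log N)}$.
\end{restatable}

\section{High-level overview}

\paragraph{Building in stages.}
Kothari \cite{Kot15} obtains nearly optimal separations by alternating two operations. Composition raises the hardness of a function but leaves it with ambiguous certificates. The cheat sheet construction \cite{ABK16} then removes the ambiguity at little cost, so that composition can be applied again. One round gives a modest exponent, and a slowly growing number of rounds gives a nearly optimal one.

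We likewise build in stages, with a published checksum whose effect resembles that of the cheat sheet. At each stage there is one true certificate among about $N$ candidates. We take the \textsc{And} of two independent copies, which doubles the size of the certificate and leaves about $N^2$ candidates. We then publish the XOR of the $(\log N)$-bit hashes of the two true halves. This brings the number of candidates back to about $N$, and they can be listed by sorting. The result is Wagner's tree \cite{Wag02} with its intermediate constraints made part of the problem, as in Equihash \cite{BK16}. After $O(\log\log N)$ stages the certificate still has polylogarithmic size, and the classical solver still runs in nearly linear time.

\paragraph{Quantum hardness.}
Suppose a quantum algorithm makes $\beta N$ queries and knows $\eps_iN$ candidates at stage $i$. A fresh query completes a candidate at stage $i$ only if it finds a known partner at every earlier stage. This has probability about $\eps_0\cdots\eps_{i-1}$, so with a Grover speedup we expect
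\begin{equation}
\eps_i\approx\beta\sqrt{\eps_0\cdots\eps_{i-1}},\qquad\text{that is,}\qquad \eps_i\approx\beta^{(3/2)^i}.
\end{equation}
Thus a small constant $\beta$ leaves no candidates after $O(\log\log N)$ stages. The same recurrence drives the approximate degree bound of Bun and Thaler \cite{BT17}, and the way of counting partial solutions comes from the analysis of multi-collisions \cite{LZ19,HM21}. The difficulty here is that many candidates may share a hash value, so that one query creates many new candidates. We control this by tracking the $\ell_2$ norm of the histogram of hash values at every node.

The proof uses Zhandry's compressed oracle \cite{Zha19} to build a multiplicative adversary \cite{Spa08}; see \cite{JZ25} for the general relation between these methods.

\paragraph{Key agreement.}
Alice publishes $N\polylog N$ puzzles, and the secret of each one unlocks one entry of a hidden table. Bob solves $\polylog N$ of them and uses the unlocked entries to make a puzzle on the hidden table. Alice knows the whole table, so she can solve it. This is the shape of the protocols of \cite{BHK+19} and of the $k$-sum-of-$k$-sums function of \cite{ABK16,Kot15}, with our puzzle at both levels.

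For security we need the two lower bounds to multiply, on average and with negligible success probability. Worst-case composition \cite{HLS07} does not give this, and the average-case theorem of \cite{BBH+17} is for an inner search problem. General results on distributional quantum query complexity have recently appeared in \cite{BE26}. We give a direct proof of the statement we need, by showing that a query to an inner puzzle acts as a fractional query, in the sense of \cite{CGM+09}, to the hidden table.

\section{Preliminaries}
\label{sec:prelim}

Logarithms are in base two, and time is measured on a random access machine. We write $A\preceq B$ if $B-A$ is positive semidefinite.

\paragraph{Queries.}
A \emph{table} is a function $h\colon X\to Y$, where $X$ is a finite set of \emph{positions} and $Y=\B^L$. On any space whose basis vectors specify a table $h$, let $O_{x,\alpha}$ be the diagonal operator with entries $(-1)^{\alpha\cdot h(x)}$, for $x\in X$ and $\alpha\in Y$. Up to Hadamard gates, a quantum query applies $O_{x,\alpha}$ controlled on a register containing $(x,\alpha)$. As usual, we put a random table in superposition in a register that the algorithm accesses only through queries, and we defer all measurements to the end.

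Our entries $h(x)$ will be very long. Honest parties read only one short block of an entry per query. In the lower bounds we let a query access the whole entry, which only helps the adversary.

\paragraph{Standard facts.}
Let $A$ be positive definite. For any matrix $B$ of suitable size,
\begin{equation}
\label{eq:flip}
B^\dagger B\preceq cA\iff BA^{-1}B^\dagger\preceq cI,
\end{equation}
since both sides say that $\norm{BA^{-1/2}}^2\le c$. If $O$ is a Hermitian unitary, then conjugating by $O$ and inverting gives
\begin{equation}
\label{eq:invert}
OAO\preceq(1+\eta)A\implies A\preceq(1+\eta)OAO\implies OA^{-1}O\preceq(1+\eta)A^{-1}.
\end{equation}
We use the Chernoff bound in the following form: a sum of independent $[0,1]$-valued variables whose total mean is at most $w/6$ exceeds $w$ with probability at most $2^{-w}$.

\paragraph{Puzzles.}
A \emph{puzzle} is given by $X$, $Y$, a finite set $S$ of secrets, and a hint function $\delta(h,s)$. An instance consists of a uniform table $h$ and an independent uniform secret $s$. The solver receives $\delta=\delta(h,s)$ and oracle access to $h$, and must output $s$. Any $s'$ with $\delta(h,s')=\delta$ is called a \emph{solution}.

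For a possible hint $\delta$, let $\cH_\delta$ have the orthonormal basis $\{\ket{h,s}:\delta(h,s)=\delta\}$. The uniform superposition $\ket{\phi_\delta}$ over this basis purifies the distribution of $(h,s)$ given $\delta$. Let $\Pi_s$ project onto the basis vectors with secret $s$.

\begin{definition}[Hard puzzles]
\label{def:hard}
A puzzle is \emph{$(\eta,\tau)$-hard} if for every possible hint $\delta$ there is a positive definite operator $\Gamma$ on $\cH_\delta$ such that
\begin{enumerate}[label=(\alph*),noitemsep]
\item $\bra{\phi_\delta}\Gamma\ket{\phi_\delta}\le1$,
\item $O_{x,\alpha}\Gamma O_{x,\alpha}\preceq(1+\eta)\Gamma$ for all $x$ and $\alpha$, and
\item $\Pi_s\preceq\tau\Gamma$ for all $s\in S$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:hard}
An algorithm with $T$ queries finds the secret of an $(\eta,\tau)$-hard puzzle with probability at most $\tau(1+\eta)^T$.
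\end{lemma}

\begin{proof}
Fix $\delta$ and follow the expectation of $\Gamma\otimes I$. It starts at most $1$ and is unchanged by operations on the workspace. A query is block diagonal in $(x,\alpha)$, so by (b) it multiplies the expectation by at most $1+\eta$. If $\{M_s\}$ is the final measurement, then the success projector satisfies $\sum_s\Pi_s\otimes M_s\preceq\tau\,\Gamma\otimes I$ by (c).
\end{proof}

\section{Database framework}
\label{sec:database}

We use a version of the compressed oracle \cite{Zha19} that turns functions of partial tables into operators. A \emph{database} is a map $D\colon X\to Y\cup\{\bot\}$. We write $D_{x\leftarrow y}$ for $D$ with its value at $x$ replaced by $y$, and $\varnothing$ for the database that is $\bot$ everywhere.

On $\mathbb{C}^Y$, let $E$ be the projector onto the uniform superposition and let $Q=I-E$. Put $P_\bot=E$ and $P_y=Q\ket y\bra yQ$ for $y\in Y$. These operators are positive semidefinite and sum to $I$. Let $\ket{\mathbf u}$ be the uniform superposition over all tables.

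\begin{definition}
For a real function $F$ on databases, let
\begin{equation}
\widehat F=\sum_DF(D)\bigotimes_{x\in X}P_{D(x)}
\qquad\text{and}\qquad
\nabla_xF(D)=\Bigl(\Ex_{y\in Y}\bigl[(F(D_{x\leftarrow y})-F(D_{x\leftarrow\bot}))^2\bigr]\Bigr)^{1/2}.
\end{equation}
\end{definition}

\begin{lemma}[Properties of database operators]
\label{lem:database}
The following hold.
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item If $F\le F'$ then $\widehat F\preceq\widehat{F'}$. Also $\widehat1=I$ and $\bra{\mathbf u}\widehat F\ket{\mathbf u}=F(\varnothing)$.
\item $O_{x,\alpha}\widehat FO_{x,\alpha}\preceq\widehat F+6\,\widehat{\nabla_xF}$.
\item Let $Z\subseteq X$ and $f\colon Y^Z\to\B$. Suppose that whenever all positions of $Z$ but one are fixed, $f=1$ with probability at most $p$ over the remaining entry. Let $F_f(D)=1$ if $D$ has no $\bot$ on $Z$ and $f(D|_Z)=1$, and let $F_f(D)=0$ otherwise. Then, viewing $f$ as a diagonal operator on tables,
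$f\preceq2\widehat{F_f}+2|Z|^2p\,I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because the $P$'s are positive semidefinite, sum to $I$, and each $P_y$ with $y\in Y$ annihilates the uniform superposition.

For (ii), fix the values of $D$ outside $x$. The corresponding terms of $\widehat F$ sum to a positive semidefinite operator on the other positions, tensored with
\[
F(D_{x\leftarrow\bot})\,I+QgQ,
\]
where $g$ is diagonal with entries $F(D_{x\leftarrow y})-F(D_{x\leftarrow\bot})$. We have $\norm{gE}=\nabla_xF(D)$, so the operator $R=QgQ-g=EgE-Eg-gE$ has norm at most $3\nabla_xF(D)$. Since $O=O_{x,\alpha}$ commutes with $g$,
\[
O\,QgQ\,O-QgQ=ORO-R\preceq6\,\nabla_xF(D)\,I.
\]
Summing over the values outside $x$ gives (ii), because $\nabla_xF$ does not depend on $D(x)$.

For (iii), let $Q_Z=\prod_{x\in Z}Q_x$, so that $\widehat{F_f}=Q_ZfQ_Z$. Order $Z$ and write $I-Q_Z=\sum_{x\in Z}E_x\prod_{x'<x}Q_{x'}$. Since $\norm{fE_x}^2=\norm{E_xfE_x}\le p$, every vector $\psi$ satisfies $\norm{f\psi}\le\norm{fQ_Z\psi}+|Z|\sqrt p\,\norm\psi$. Squaring gives the claim.
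\end{proof}

\section{A puzzle without a quantum speedup}
\label{sec:puzzle}

Let $N=2^m$ be sufficiently large, and set
\begin{equation}
t=\lceil\log m\rceil,\qquad d=22t,\qquad k=2^d,\qquad\eta=m^3/N.
\end{equation}
Note that $k\le(2m)^{22}=\polylog N$.

\paragraph{The construction.}
Take a complete binary tree of depth $d$ with leaf set $[k]$, and identify each node $v$ with the set of leaves below it. Leaves have height $0$. The positions are $X=[k]\times[N]$ and the secrets are $S=[N]^k$. A tuple $s\in[N]^v$ \emph{uses} the positions $(\ell,s_\ell)$ for $\ell\in v$.

The entry $h(\ell,j)$ consists of one block $h(\ell,j)[v,s]$ for every node $v\ni\ell$ and every $s\in[N]^v$ with $s_\ell=j$. The block has $tm$ bits if $v$ is the root, and $m$ bits otherwise. The \emph{key} of $s\in[N]^v$ is
\begin{equation}
\key_v(s)=\bigoplus_{\ell\in v}h(\ell,s_\ell)[v,s].
\end{equation}
We also write $\key_v(s)$ for $\key_v(s|_v)$ when $s$ is a longer tuple. Keys of distinct pairs $(v,s)$ use disjoint blocks, so they are independent and uniform. Moreover, if one entry is uniform and all the others are fixed, then the keys of the tuples that use this entry are still independent and uniform.

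The hint for $s\in[N]^k$ consists of
\begin{equation}
\delta_v=\key_{v'}(s)\oplus\key_{v''}(s)
\end{equation}
for every internal node $v$ with children $v'$ and $v''$, together with $\delta_*=\key_{\mathrm{root}}(s)$. It can be computed in time $\polylog N$ from the $k$ entries used by $s$. For fixed $s$, it is uniform over $N^{k-1+t}$ values.

Given a hint, we define \emph{items} in stages. For a leaf $v$, every element of $[N]^v$ is a $v$-item. For an internal node $v$, a tuple $s\in[N]^v$ is a $v$-item if its two halves are items of the children $v',v''$ and $\key_{v'}(s)\oplus\key_{v''}(s)=\delta_v$. The solutions are the root items whose key is $\delta_*$.

\begin{lemma}[Classical solver]
\label{lem:solver}
All solutions of a random instance can be listed in expected time $N\polylog N$. The secret is the only solution except with probability at most $2N^{1-t}$.
\end{lemma}

\begin{proof}
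Fix the secret $s$, and let $n_i$ be the expected number of items at a node of height $i$. Then $n_0=N$. Consider a node $v$ with children $v'$ and $v''$. The sets of items at $v'$ and $v''$ are independent of each other and of all keys at $v'$ and $v''$. The pair of halves of $s|_v$ always forms a $v$-item, and every other pair of items forms one with probability $1/N$. Hence $n_{i+1}\le1+n_i^2/N$, and induction gives
\[
n_i\le N(1+1/N)^{2^i-1}\le2N.
\]
The solver goes up the tree. At each node it computes the keys of the items of the two children, sorts them, and lists the matching pairs. This takes time $\polylog N$ per item, and there are fewer than $2k$ nodes. Finally, each root item other than $s$ has key $\delta_*$ with probability $N^{-t}$.
\end{proof}

\paragraph{The potential function.}
Fix a hint $\delta$. The $v$-items \emph{of a database} $D$ are defined as above, using only tuples whose positions all have entries in $D$. For a node $v$ other than the root, let $a_v(z)$ be the number of $v$-items of $D$ with key $z$, and let $C_v(D)=\sum_za_v(z)^2$. Put
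\begin{equation}
\eps_i=\max\bigl\{6^{-(3/2)^i},\,N^{-1/4}\bigr\}\le\tfrac16.
\end{equation}
We will use that
\begin{equation}
\label{eq:eps}
\sqrt{\eps_0\cdots\eps_{i-1}}\le6\eps_i\quad\text{for all }i\ge0,
\qquad\text{and}\qquad
\eps_0\cdots\eps_{d-1}\le N^{-5t}.
\end{equation}
Indeed, up to and including the first $i$ with $\eps_i=N^{-1/4}$, the left side of the first inequality equals $6^{1-(3/2)^i}$. After that it decreases while $\eps_i$ stays fixed. The second inequality holds because $\eps_i=N^{-1/4}$ for all $i\ge2t$.

Writing $|v|=2^{i(v)}$ and $b=2t\ln N$, define
\begin{equation}
\Phi(D)=\#\{\text{root items of }D\}+\sum_{v\ne\mathrm{root}}\frac{C_v(D)}{\eps_{i(v)}N}
\qquad\text{and}\qquad
F(D)=\exp\bigl(b\min\{1,\Phi(D)\}\bigr).
\end{equation}
Adding an entry to $D$ cannot decrease $F$. We have $F\ge1$ and $F(\varnothing)=1$, and $F(D)=e^b=N^{2t}$ whenever $D$ has a root item.

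\begin{lemma}[Growth of the potential]
\label{lem:growth}
For every position $x$ and database $D$, we have $\nabla_xF(D)\le(\eta/6)F(D)$.
\end{lemma}

\begin{proof}
The left side does not depend on $D(x)$ and $F(D_{x\leftarrow\bot})\le F(D)$, so we may assume that $D(x)=\bot$. If $\Phi(D)\ge1$ the left side is zero. So assume $\Phi(D)<1$, which gives $C_v(D)\le\eps_{i(v)}N$ for every $v$ other than the root.

Let $v_0,\ldots,v_d$ be the path from the leaf of $x$ to the root, and let $v_i'$ be the sibling of $v_i$. Add a uniform entry $y$ at $x$. This leaves all old items and their keys unchanged, and creates new items only along the path. Let $J_i$ be the number of new $v_i$-items, so $J_0=1$.

We reveal the blocks of $y$ in order of height. For $i<d$, the set of new $v_i$-items is determined by the blocks of height less than $i$. Given those blocks, their keys $z_1,\ldots,z_{J_i}$ are independent and uniform. With all histograms taken in $D$, we have
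\begin{equation}
J_{i+1}=\sum_{j\le J_i}a_{v_i'}(z_j\oplus\delta_{v_{i+1}}),
\end{equation}
and $C_{v_i}$ increases by $2A_i+B_i$, where
\begin{equation}
A_i=\sum_{j\le J_i}a_{v_i}(z_j)\qquad\text{and}\qquad B_i=\#\{(j,j'):z_j=z_{j'}\}.
\end{equation}
Each of $J_{i+1}$ and $A_i$ is thus a sum of $J_i$ independent copies of an integer variable $\zeta$ with $0\le\zeta\le\sqrt N$ and $\Ex\zeta\le\Ex\zeta^2\le\eps_i$. By Cauchy--Schwarz, each has second moment at most $\eps_i\Ex J_i^2$. Therefore
\begin{equation}
\label{eq:moments}
\Ex J_i^2\le\eps_0\cdots\eps_{i-1}\quad(i\le d)
\qquad\text{and}\qquad
\Ex A_i^2\le\eps_0\cdots\eps_{i-1}\quad(i<d).
\end{equation}

Next we rule out large jumps. Let $w=6tm$. Call $y$ \emph{good} if $J_d=0$ and, for every $i<d$, we have $J_{i+1}\le w\sqrt N$ and $A_i\le w\sqrt N$, and no key is shared by more than $w$ new $v_i$-items. Suppose that $J_i\le w\sqrt N$. Then $J_{i+1}/\sqrt N$, $A_i/\sqrt N$, and the number of new $v_i$-items with any given key are all sums of independent $[0,1]$-valued variables with total mean at most $w/6$. So the conditions at height $i$ fail with probability at most $(N+2)2^{-w}$. Also $\Pr[J_d\ge1]\le\Ex J_d^2\le N^{-5t}$ by \eqref{eq:eps} and \eqref{eq:moments}. Hence
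\begin{equation}
\label{eq:bad}
\Pr[y\text{ is not good}]\le N^{-5t}+d(N+2)N^{-6t}\le2N^{-5t}.
\end{equation}

If $y$ is good then $B_i\le wJ_i$, so $\Phi$ increases by at most
\[
\Psi=\sum_{i<d}\frac{2A_i+wJ_i}{\eps_iN}.
\]
For good $y$ we also have $\Psi\le3dw^2N^{-1/4}\le1/b$. Consequently $F(D_{x\leftarrow y})/F(D)-1$ lies in $[0,2b\Psi]$ for good $y$, and it lies in $[0,N^{2t}]$ for all $y$. By \eqref{eq:eps}, \eqref{eq:moments}, and Minkowski's inequality, $(\Ex\Psi^2)^{1/2}\le6d(w+2)/N$. Together with \eqref{eq:bad}, this gives
\begin{equation}
\frac{\nabla_xF(D)}{F(D)}\le\frac{12bd(w+2)}{N}+N^{2t}\sqrt{2N^{-5t}}=O\Bigl(\frac{t^3m^2}{N}\Bigr),
\end{equation}
which is at most $\eta/6$ for large $N$.
\end{proof}

The potential describes a uniform table that is independent of the hint. We now transfer it to the distribution in which a solution is planted.

\begin{lemma}[Hardness of the puzzle]
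\label{lem:planted}
The puzzle is $(\eta,N^{-t})$-hard.
\end{lemma}

\begin{proof}
Fix $\delta$, and let $O=O_{x,\alpha}$ be any query. Lemmas~\ref{lem:database} and~\ref{lem:growth} give
\begin{equation}
\label{eq:null}
\widehat F\succeq I,\qquad\bra{\mathbf u}\widehat F\ket{\mathbf u}=1,\qquad O\widehat FO\preceq(1+\eta)\widehat F.
\end{equation}
For $s\in S$, let $f_s(h)$ indicate that $s$ is a root item of $h$. This depends on the $k$ entries used by $s$. If all but one of them are fixed, then the $d$ constraints above the remaining leaf hold with probability $N^{-d}$. Since $F_{f_s}\le N^{-2t}F$, Lemma~\ref{lem:database}(iii) gives
\begin{equation}
\label{eq:final}
f_s\preceq2N^{-2t}\widehat F+2k^2N^{-d}I\preceq3N^{-2t}\widehat F.
\end{equation}

The dimension of $\cH_\delta$ is $|Y^X|\,N^k/N^{k-1+t}=|Y^X|/N^{t-1}$. Define a linear map $A$ from the space of tables to $\cH_\delta$ by
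\[
A\ket h=N^{(t-1)/2}\sum_{s:\,\delta(h,s)=\delta}\ket{h,s}.
\]
Then $A\ket{\mathbf u}=\ket{\phi_\delta}$ and $AO=OA$. Every solution is a root item, so \eqref{eq:final} gives $A^\dagger\Pi_sA\preceq N^{t-1}f_s\preceq3N^{-t-1}\widehat F$. Set
\[
K=A\widehat F^{-1}A^\dagger+N^{-t-1}I\qquad\text{and}\qquad\Gamma=K^{-1}.
\]
We check the three conditions of Definition~\ref{def:hard}.

By \eqref{eq:flip} and \eqref{eq:null}, $\ket{\mathbf u}\bra{\mathbf u}\preceq\widehat F^{-1}$. Hence $\ket{\phi_\delta}\bra{\phi_\delta}\preceq K$, which is (a) by \eqref{eq:flip}. By \eqref{eq:invert}, $O\widehat F^{-1}O\preceq(1+\eta)\widehat F^{-1}$. Hence $OKO\preceq(1+\eta)K$, and (b) follows from \eqref{eq:invert}. Finally, \eqref{eq:flip} gives $\Pi_sA\widehat F^{-1}A^\dagger\Pi_s\preceq3N^{-t-1}I$. Hence $\Pi_sK\Pi_s\preceq4N^{-t-1}I\preceq N^{-t}I$, which is (c) by \eqref{eq:flip}.
\end{proof}

By Lemma~\ref{lem:hard}, an algorithm with at most $1/\eta=N/m^3$ queries succeeds with probability at most $eN^{-t}$. With Lemma~\ref{lem:solver}, this proves Theorem~\ref{thm:puzzle}.

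\puzzle*

\section{Composing a puzzle with itself}
\label{sec:compose}

In this section the puzzle is arbitrary.

\begin{definition}[Composed game]
\label{def:game}
For each position $u\in X$, take an independent instance $(h_u,s_u)$ of the puzzle. Independently take a uniform table $G\colon X\times S\to Y$ and a uniform $\sigma\in S$. The \emph{hidden table} is $g(u)=G(u,s_u)$. An algorithm receives the hints $\delta^u=\delta(h_u,s_u)$ for all $u$ and the hint $\delta'=\delta(g,\sigma)$. It may query $G$ and all the $h_u$ in superposition, and it wins if it outputs $\sigma$.
\end{definition}

\begin{theorem}
\label{thm:compose}
Suppose the puzzle is $(\eta,\tau)$-hard with $\eta\le1$. If an algorithm with $T$ queries wins the composed game with probability $p$, then
\[
\sqrt p\le\sqrt{\tau(1+\eta^2)^T}+2(|X|+4T)\,\tau^{1/4}.
\]
\end{theorem}

We need two lemmas. The first provides a unitary that is close to $I$ on an untouched puzzle, is close to $-I$ when the secret is known, and changes slowly under queries.

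\begin{lemma}
\label{lem:switch}
Under the hypothesis of Theorem~\ref{thm:compose}, for every $\delta$ there is a unitary $U$ on $\cH_\delta$ such that, for all secrets $s$ and queries $O=O_{x,\alpha}$,
\[
\norm{(U-I)\phi_\delta}\le2\tau^{1/4},\qquad
\norm{(U+I)\Pi_s}=\norm{\Pi_s(U+I)}\le2\tau^{1/4},\qquad
\norm{OUO-U}\le2\eta.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be as in Definition~\ref{def:hard}, let $\lambda=\tau^{-1/2}$, and set
\[
U=(\lambda-\mathrm i\Gamma)(\lambda+\mathrm i\Gamma)^{-1}=2\lambda(\lambda+\mathrm i\Gamma)^{-1}-I.
\]
Since $\lambda^2+\gamma^2\ge2\lambda\gamma$ for each eigenvalue $\gamma$ of $\Gamma$,
\[
(U-I)^\dagger(U-I)\preceq2\Gamma/\lambda\qquad\text{and}\qquad(U+I)^\dagger(U+I)=(U+I)(U+I)^\dagger\preceq2\lambda\Gamma^{-1}.
\]
The first two claims follow from $\bra{\phi_\delta}\Gamma\ket{\phi_\delta}\le1$ and $\Pi_s\Gamma^{-1}\Pi_s\preceq\tau I$.

Let $\Gamma'=O\Gamma O$. By \eqref{eq:invert}, $(1+\eta)^{-1}\Gamma\preceq\Gamma'\preceq(1+\eta)\Gamma$. So $\Gamma-\Gamma'=\Gamma^{1/2}\Delta\Gamma^{1/2}$ with $\norm\Delta\le\eta$, and
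\[
OUO-U=2\lambda\,(\lambda+\mathrm i\Gamma')^{-1}\Gamma^{1/2}\,(\mathrm i\Delta)\,\Gamma^{1/2}(\lambda+\mathrm i\Gamma)^{-1}.
\]
We have $\norm{\Gamma^{1/2}(\lambda+\mathrm i\Gamma)^{-1}}\le(2\lambda)^{-1/2}$. The same bound for $\Gamma'$, with $\Gamma\preceq(1+\eta)\Gamma'$, gives $\norm{(\lambda+\mathrm i\Gamma')^{-1}\Gamma^{1/2}}\le(1+\eta)^{1/2}(2\lambda)^{-1/2}$. The product is at most $\eta\sqrt{1+\eta}\le2\eta$.
\end{proof}

The second lemma says that a fraction of a query makes only a fraction of the progress.

\begin{lemma}
\label{lem:fraction}
Let $O$ be a Hermitian unitary and let $\Gamma$ be positive definite with $O\Gamma O\preceq(1+\eta)\Gamma$. Let $P_\pm=(I\pm O)/2$, let $R$ be a unitary on another space, and let $W=P_+\otimes I+P_-\otimes R$. Then
\[
W^\dagger(\Gamma\otimes I)W\preceq\bigl(1+\tfrac\eta2\norm{R-I}\bigr)\,\Gamma\otimes I.
\]
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_0+B+B^\dagger$, where $\Gamma_0=P_+\Gamma P_++P_-\Gamma P_-$ and $B=P_+\Gamma P_-$. Conjugation by $O$ fixes $\Gamma_0$ and negates $B$. So the hypothesis and its conjugate give $\pm(B+B^\dagger)\preceq r\Gamma_0$ with $r=\eta/(2+\eta)$. It follows that $\norm{\Gamma_0^{-1/2}B\Gamma_0^{-1/2}}\le r$ and $\Gamma_0\preceq\Gamma/(1-r)$. Now
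\[
W^\dagger(\Gamma\otimes I)W-\Gamma\otimes I=B\otimes(R-I)+B^\dagger\otimes(R-I)^\dagger.
\]
This operator is off-diagonal with respect to $P_\pm$, so it is at most $r\norm{R-I}\,\Gamma_0\otimes I$. The claim follows since $r/(1-r)=\eta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compose}]
We may sample $G$ by choosing independent uniform tables $g$ and $G'$, and setting $G(u,s)=g(u)$ if $s=s_u$ and $G(u,s)=G'(u,s)$ otherwise. Then $(g,\sigma)$ is an instance of the puzzle, independent of the other instances and of $G'$.

Condition on $G'$ and on all the hints. We purify the remaining randomness using an \emph{outer} register in state $\ket{\phi_{\delta'}}$ and, for each $u$, an \emph{inner} register in state $\ket{\phi_{\delta^u}}$. We also add a register $c_u$ with basis $Y$ for each $u$, which stays in state $\ket0$ throughout the algorithm. Let $\psi_j$ be the joint state after $j$ queries, and let $\epsilon=2\tau^{1/4}$.

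\emph{A change of basis.} Let $\mathsf C_u$ be the Hermitian unitary that maps $c_u$ to $c_u\oplus g(u)$, and let $P_u=(I-\mathsf C_u)/2$. Let $U_u$ be the unitary of Lemma~\ref{lem:switch} on the $u$th inner register. Define
\[
V_u=(I-P_u)\otimes I+P_u\otimes U_u\qquad\text{and}\qquad V=\prod_uV_u.
\]
Informally, $V_u$ copies $g(u)$ into $c_u$ to the extent that puzzle $u$ has been solved. The $V_u$ commute with each other, are diagonal in the outer register, and do not act on the workspace. We have $V_u-I=P_u\otimes(U_u-I)$ and $V_u-\mathsf C_u=P_u\otimes(U_u+I)$. In particular,
\begin{equation}
\label{eq:start}
\norm{V\psi_0-\psi_0}\le|X|\epsilon.
\end{equation}

Let $\Gamma$ be the operator of Definition~\ref{def:hard} on the outer register, extended by the identity. For each value of the query register, let $O$ be the operator that the query applies. We will define a unitary $W$ such that
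\begin{equation}
\label{eq:step}
W^\dagger\Gamma W\preceq(1+\eta^2)\Gamma\qquad\text{and}\qquad\norm{VO\psi-WV\psi}\le4\epsilon\norm\psi
\end{equation}
for all $\psi$ in which every $c_u$ is $0$.

\emph{Queries to $h_u$.} Here $O$ acts only on the $u$th inner register. Set
\[
W=VOV^\dagger=\bigl((I-P_u)\otimes I+P_u\otimes R\bigr)\,O,\qquad\text{where }R=U_uOU_u^\dagger O.
\]
The second part of \eqref{eq:step} holds with no error. Lemma~\ref{lem:switch} gives $\norm{R-I}\le2\eta$. In the Hadamard basis of $c_u$, the operator $\mathsf C_u$ is block diagonal, and its blocks are the queries $(-1)^{\alpha\cdot g(u)}$ to the outer puzzle. Since $O$ commutes with $\Gamma$, applying Lemma~\ref{lem:fraction} to each block gives the first part.

\emph{Queries to $G$.} Suppose the query register holds $((u,s),\alpha)$. Let $\Pi$ project the $u$th inner register onto the secret $s$, and let $\theta=(-1)^{\alpha\cdot G'(u,s)}$. Then $O=\theta I+\Pi Z$, where $Z=(-1)^{\alpha\cdot g(u)}-\theta$. Set
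\[
W=\theta I+\Pi Z',\qquad\text{where }Z'=(-1)^{\alpha\cdot c_u}-\theta.
\]
This is the same query answered from $c_u$. It does not act on the outer register, so the first part of \eqref{eq:step} holds. The $V_{u'}$ with $u'\ne u$ commute with $W$, so
\[
\norm{VO\psi-WV\psi}=\norm{V_u\Pi Z\psi-Z'\Pi V_u\psi}.
\]
By Lemma~\ref{lem:switch}, replacing $V_u$ by $\mathsf C_u$ changes each of the two terms by at most $2\epsilon\norm\psi$. After this replacement the two terms are equal, because $c_u=0$ in $\psi$. This proves \eqref{eq:step}.

\emph{Conclusion.} Queries are block diagonal in the query register, so \eqref{eq:step} also holds for the full query and the corresponding controlled $W$. Let $\xi_j$ be the states obtained by starting from $\psi_0$ and running the algorithm with $W$ in place of each query. Workspace operations commute with $V$ and $\Gamma$. So \eqref{eq:start} and \eqref{eq:step} give
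\[
\norm{V\psi_T-\xi_T}\le(|X|+4T)\epsilon\qquad\text{and}\qquad\bra{\xi_T}\Gamma\ket{\xi_T}\le(1+\eta^2)^T.
\]
The projector $\Pi_{\mathrm{win}}$ onto the event that the output equals $\sigma$ commutes with $V$. It satisfies $\Pi_{\mathrm{win}}\preceq\tau\Gamma$ as in Lemma~\ref{lem:hard}. Therefore
\[
\norm{\Pi_{\mathrm{win}}\psi_T}=\norm{\Pi_{\mathrm{win}}V\psi_T}\le\sqrt{\tau(1+\eta^2)^T}+(|X|+4T)\epsilon.
\]
This holds for every value of $G'$ and of the hints, so it bounds $\sqrt p$.
\end{proof}

\section{Key agreement}
\label{sec:ka}

We now return to the puzzle of Section~\ref{sec:puzzle}. By domain separation, one random oracle provides tables $h_u$ for $u\in X$, a table $G\colon X\times S\to Y$, and a function $\mathsf{R}\colon S\to\B^{tm}$, all independent and uniform. Each block of these tables has $\polylog N$ bits and an address of $\polylog N$ bits. An oracle with one-bit answers would therefore also suffice.

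\paragraph{The protocol.}
\begin{enumerate}[itemsep=2pt]
\item For every $u\in X$, Alice picks a uniform $s_u\in S$ and sends $\delta^u=\delta(h_u,s_u)$.
\item Bob picks a uniform $\sigma\in S$ and lists the solutions of the $k$ puzzles $u=(\ell,\sigma_\ell)$, for $\ell\in[k]$. He aborts if any of them has more than one solution. Otherwise he knows these $s_u$, so he can read the entries $g(u)=G(u,s_u)$ used by $\sigma$. He sends $\delta'=\delta(g,\sigma)$, and his key is $\mathsf R(\sigma)$.
\item Alice knows every $s_u$, so she can read any block of $g$. She lists the solutions of the puzzle with table $g$ and hint $\delta'$, and aborts if there is more than one. Otherwise the solution is $\sigma$, and her key is $\mathsf R(\sigma)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the \emph{ideal execution} in which Bob is handed the secrets he needs and never aborts. Its transcript is distributed as in Definition~\ref{def:game}. By Lemma~\ref{lem:solver}, it coincides with the real execution except with probability $2kN^{1-t}$.

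Alice computes $kN$ hints and solves one puzzle. Bob solves $k$ puzzles and computes one hint. Whenever Alice runs the solver, her input is the same as in the ideal execution, where it is a random instance. By Lemma~\ref{lem:solver}, both parties run in expected time at most $n=N\polylog N$, and they agree except with probability $2(k+1)N^{1-t}$.

Now let $T\le\eta^{-2}=N^2/m^6$. By Lemma~\ref{lem:planted} and Theorem~\ref{thm:compose}, with $|X|=kN\le N^2$, every algorithm with at most $T$ queries wins the composed game with probability at most $p$, where
\begin{equation}
\sqrt p=12N^{2-t/4}.
\end{equation}

It remains to pass from finding $\sigma$ to distinguishing the key. This is the usual hybrid argument \cite{BBBV97,Unr14}. In the ideal execution, let $r$ be an independent uniform string, and let $\mathsf R'$ be $\mathsf R$ with its value at $\sigma$ replaced by $r$. Running Eve with oracle $\mathsf R$ and challenge $r$ is the experiment with a random key. Running her with $\mathsf R'$ and $r$ is the experiment with Bob's key.

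Fix all the classical randomness. Let $q_j$ be the probability that, in the first experiment, measuring Eve's $j$th query yields a query to $\mathsf R$ at $\sigma$. The two oracles differ only at this point, so her final states in the two experiments are at distance at most $2\sum_{j\le T}\sqrt{q_j}$. In the first experiment $\mathsf R$ and $r$ are independent of everything else. An algorithm for the composed game can therefore sample them itself, run Eve, and output her measured $j$th query. Hence $\Ex q_j\le p$, and by concavity her advantage in the ideal execution is at most $2T\sqrt p$.

Her advantage in the real execution is thus at most
\begin{equation}
24N^{4-t/4}+4kN^{1-t}=N^{-\Omega(\log\log N)}.
\end{equation}
Since $n=N\polylog N$, we have $N^2/m^6\ge n^2/\log^Cn$ for a suitable constant $C$.
\end{proof}

We have thus proved our main theorem.

\main*

\begin{thebibliography}{BBBV97}
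\small

\bibitem[ABK16]{ABK16}
S.~Aaronson, S.~Ben-David, and R.~Kothari.
Separations in query complexity using cheat sheets. STOC 2016.

\bibitem[BBBV97]{BBBV97}
C.~H. Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani.
Strengths and weaknesses of quantum computing. \emph{SIAM J. Comput.} 26(5), 1997.

\bibitem[BBH+17]{BBH+17}
A.~Belovs, G.~Brassard, P.~H{\o}yer, M.~Kaplan, S.~Laplante, and L.~Salvail.
Provably secure key establishment against quantum adversaries. TQC 2017. arXiv:1704.08182.

\bibitem[BE26]{BE26}
S.~Ben-David and M.~H. Ebtehaj.
Distributional quantum query complexity. arXiv:2610.06835, 2026.

\bibitem[BHK+19]{BHK+19}
G.~Brassard, P.~H{\o}yer, K.~Kalach, M.~Kaplan, S.~Laplante, and L.~Salvail.
Key establishment \`a la Merkle in a quantum world. \emph{J. Cryptology} 32, 2019. Preliminary version in CRYPTO 2011. arXiv:1108.2316.

\bibitem[BK16]{BK16}
A.~Biryukov and D.~Khovratovich.
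Equihash: asymmetric proof-of-work based on the generalized birthday problem. NDSS 2016.

\bibitem[BM09]{BM09}
B.~Barak and M.~Mahmoody.
Merkle puzzles are optimal: an $O(n^2)$-query attack on any key exchange from a random oracle. CRYPTO 2009. arXiv:0801.3669.

\bibitem[Bou26]{Bou26}
S.~Bouaziz--Ermann.
Classical key agreement with near-quadratic quantum security. arXiv:2611.35583, 2026.

\bibitem[BS08]{BS08}
G.~Brassard and L.~Salvail.
Quantum Merkle puzzles. ICQNM 2008.

\bibitem[BT17]{BT17}
M.~Bun and J.~Thaler.
A nearly optimal lower bound on the approximate degree of $\mathrm{AC}^0$. FOCS 2017.

\bibitem[CGM+09]{CGM+09}
R.~Cleve, D.~Gottesman, M.~Mosca, R.~Somma, and D.~Yonge-Mallo.
Efficient discrete-time simulations of continuous-time quantum query algorithms. STOC 2009.

\bibitem[HL\v{S}07]{HLS07}
P.~H{\o}yer, T.~Lee, and R.~\v{S}palek.
Negative weights make adversaries stronger. STOC 2007.

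\bibitem[HM21]{HM21}
Y.~Hamoudi and F.~Magniez.
Quantum time-space tradeoff for finding multiple collision pairs. TQC 2021.

\bibitem[IR89]{IR89}
R.~Impagliazzo and S.~Rudich.
Limits on the provable consequences of one-way permutations. STOC 1989.

\bibitem[JZ25]{JZ25}
S.~Jeffery and S.~Zur.
The compressed oracle is a worthy (multiplicative) adversary. arXiv preprint, 2025.

\bibitem[Kot15]{Kot15}
R.~Kothari.
Nearly optimal separations between communication (or query) complexity and partitions. arXiv preprint, December 2015.

\bibitem[LZ19]{LZ19}
Q.~Liu and M.~Zhandry.
On finding quantum multi-collisions. EUROCRYPT 2019.

\bibitem[Mer78]{Mer78}
R.~C. Merkle.
Secure communications over insecure channels. \emph{Commun. ACM} 21(4), 1978.

\bibitem[\v{S}pa08]{Spa08}
R.~\v{S}palek.
The multiplicative quantum adversary. CCC 2008.

\bibitem[Unr14]{Unr14}
D.~Unruh.
Revocable quantum timed-release encryption. EUROCRYPT 2014.

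\bibitem[Wag02]{Wag02}
D.~Wagner.
A generalized birthday problem. CRYPTO 2002.

\bibitem[Zha19]{Zha19}
M.~Zhandry.
How to record quantum queries, and applications to quantum indifferentiability. CRYPTO 2019.

\end{thebibliography}

\end{document}
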